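\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert#1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Non-existence of uniform and coarse embeddings\\ of $L^p$ into $\ell^p$ for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $2<q<\infty$ the space $L^q$ admits neither a uniform nor a coarse embedding into any $\ell^p$, $p<\infty$, or even into $\ell^p(\ell^2)$. This completes the classification of the spaces $\ell^p$ and $L^p$, $1\le p<\infty$, with respect to embeddings of either kind. The proof averages an embedding over a large finite configuration, chosen so that the average does not escape to an ultrapower. Two rigidity theorems follow for $2<p<\infty$. A subspace of $L^p$ embeds uniformly or coarsely into $\ell^p$ exactly when it embeds linearly into $\ell^p\oplus\ell^2$. For an arbitrary Banach space $X$, the sum $\ell^p(X)$ embeds uniformly or coarsely into $\ell^p$ exactly when $X$ embeds linearly into $\ell^p$.

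\medskip\noindent
{\em Keywords:} coarse embedding, uniform embedding, Lebesgue spaces, Hamming graphs, concentration of measure, Mazur map.

\noindent{\em MSC:} 46B80, 46B85, 46B25, 51F30.
\end{abstract}

\section{Introduction}

A theorem of Mendel and Naor \cite{MN08} determines when $L^q$ embeds uniformly or coarsely into $L^p$: for finite $p,q\ge1$, this happens exactly when $q\le\max\{p,2\}$. The same condition governs embeddings of $\ell^q$ into $\ell^p$ and into $L^p$. For embeddings of $L^q$ into $\ell^p$ the condition is necessary, and $q\le 2$ is sufficient. The range $2<q\le p$ has, to our knowledge, remained undecided. Its central case is the question of whether $L^p$ embeds into $\ell^p$ when $p>2$. For background, see \cite{BL,Kal08,Bau}.

Let us recall the notions involved. A map $f$ between metric spaces is a {\em uniform embedding} if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. It is a {\em coarse embedding} if the distance between $f(x)$ and $f(y)$ is bounded above and below by two non-decreasing functions of $d(x,y)$ that tend to infinity. Such maps may preserve very little linear structure. Nowak \cite{Now} embedded $\ell^2$ coarsely into every $\ell^p$, and a recent preprint \cite{cot} constructs a space of finite cotype into which all separable metric spaces embed in both senses.

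Most known obstructions are local, that is, they concern finite subsets. This is true of the theorem of Johnson and Randrianarivony \cite{JR} that $\ell^q$, $q>2$, does not embed coarsely into $\ell^2$, and of metric cotype \cite{MN08}. It is also true of Pestov's theorem \cite{Pes} that the Urysohn space embeds into no uniformly convex space. Pestov averages an embedding over finite groups of isometries, obtaining a much more regular embedding into an ultrapower of an $\ell^2$-sum of copies of the target.

No local argument can separate $L^p$ from $\ell^p$. An ultrapower of $\ell^p$ contains $L^p$, and every locally finite subset of $L^p$ has a bi-Lipschitz embedding into $\ell^p$ \cite{Ost}. The non-local obstructions of Kalton \cite{Kal07} and of Baudier, Lancien and Schlumprecht \cite{BLS} do not apply either: they concern reflexivity and targets such as Tsirelson's space. The two spaces have been separated under stronger assumptions on the map. Gorelik \cite{Gor} showed that they are not uniformly homeomorphic for $p>2$. Kalton and Randrianarivony \cite{KR} showed that $\ell^p(\ell^2)$, and hence $L^p$, has no embedding into $\ell^p\oplus\ell^2$ that is bi-Lipschitz at large distances. In view of Nowak's theorem, $\ell^2$ alone cannot be the obstruction for general embeddings.

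In this paper we settle the remaining range. {\em If $1\le r<q<\infty$, then $\ell^q(\ell^r)$ embeds neither uniformly nor coarsely into any $\ell^p$, $p<\infty$} (Theorem \ref{th:A}). Taking $r=2$, we find that {\em $L^q$ embeds into $\ell^p$ if and only if $q\le2$.} Moreover, {\em $L^q$, $q>2$, does not even embed into $\ell^p(\ell^2)$} (Theorem \ref{th:B}). Thus, for $p>2$, each of the spaces
\[\ell^2,\qquad \ell^p,\qquad \ell^p(\ell^2),\qquad L^p\]
embeds into the next one and not into the previous one. In particular, the last two are not uniformly homeomorphic. Combined with the linear theory, these results give the two rigidity theorems stated in the abstract (Section \ref{s:lin}).

Our method is again an averaging argument, now designed to retain information that an ultrapower loses. Averaging an embedding of $\ell^q(E)$ over small perturbations of many summands produces a map on one summand that is very regular at small scales. This would contradict a theorem of Kalton and Randrianarivony on Hamming graphs, except that the averaged map may use coordinates of $\ell^p$ that run off to infinity as more points are considered. We prevent this by filling the other summands with very many copies of the points under consideration. The distant coordinates then form a bounded map, and a bounded map cannot distinguish that many summands.

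Several ingredients are borrowed. Smoothing over a cube comes from the theory of metric cotype \cite{MN08}. Planting one instance among many random ones is the direct sum method of communication complexity \cite{BJKS}, used for norms in \cite{AKR}. Transferring an inequality from $L^2$ to $L^p$ by the Mazur map follows Matou\v sek \cite{Mat}. Lemma \ref{l:conc} is the usual concentration argument of Milman \cite{MS}, and Lemma \ref{l:ham} is a finite form of the argument in \cite{KR}. The main new step is Theorem \ref{th:main}.

\section{Embeddings between Lebesgue spaces}

All Banach spaces are real, and all exponents lie in $[1,\infty)$. We write $L^p$ for $L^p[0,1]$, and $\ell^p(E)$ and $\ell^p_m(E)$ for the $\ell^p$-sums of countably many and of $m$ copies of $E$. Recall that $\ell^p(L^p)$ is isometric to $L^p$, and that $L^p$ contains $\ell^2$, and hence $\ell^p(\ell^2)$, isometrically.

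For a map $f$ between Banach spaces put
\begin{align*}
\omega_f(t)&=\sup\{\norm{f(x)-f(y)}\colon\norm{x-y}\le t\},\\
\rho_f(R)&=\inf\{\norm{f(x)-f(y)}\colon\norm{x-y}=R\}.
\end{align*}
If $\omega_f(1)\le1$, subdividing a segment gives $\norm{f(x)-f(y)}\le1+\norm{x-y}$. Suppose that $X\neq0$ embeds into $Y$ uniformly or coarsely. Rescaling the domain and the range, we see that
\begin{equation}\label{eq:gap}
\text{for every $C$ there are $f\colon X\to Y$ and $R>0$ with $\omega_f(1)\le1$ and $\rho_f(R)>C$.}
\end{equation}
This is the only consequence of embeddability that we use.

The following facts are known.

\begin{theorem}\label{th:known}
Each statement below holds for uniform and for coarse embeddings.
\begin{enumerate}
\item[(a)] If $p\le2$, then $L^p$ embeds into $\ell^2$ {\rm\cite{Sch}}.
\item[(b)] The space $\ell^2$ embeds into every $\ell^p$ {\rm\cite{AMM,BL,Now}}.
\item[(c)] If $q\le p$, then $\ell^q$ embeds into $\ell^p$ {\rm\cite{AB}}, $L^q$ embeds into $L^p$ {\rm\cite{MN04}}, and $\ell^q(\ell^2)$ embeds into $\ell^p(\ell^2)$.
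\item[(d)] If $q>\max\{p,2\}$, then $\ell^q$ does not embed into $L^p$ {\rm\cite{MN08}}. \qed
\end{enumerate}
\end{theorem}

For the last embedding in (c), apply in every summand Schoenberg's map $\ell^2\to\ell^2$ that fixes zero and raises distances to the power $q/p$ \cite{Sch}.

By (a), it suffices to prove our non-embedding theorems for $p\ge2$. {\em From now on $p\ge2$, unless stated otherwise.}

\section{Averaging over cubes}

For a random vector $V$ write $\tn V=(\E\norm V^p)^{1/p}$. Until Section \ref{s:lin}, all auxiliary random variables take finitely many values, so the maps we consider need not be measurable.

We use the Efron--Stein inequality in the following form. Let $x=(x_1,\dots,x_K)$ have independent entries, let $x'$ be an independent copy, and let $x^{[i]}$ be $x$ with $x_i$ replaced by $x_i'$. For every function $H$ with values in a Hilbert space,
\begin{equation}\label{eq:ES}
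\E\norm{H(x)-H(x')}^2\le\sum_{i=1}^K\E\norm{H(x)-H(x^{[i]})}^2 .
\end{equation}

For $\Psi\colon\{\pm1\}^M\to L^p$ put $\Psi_0=\E_\e\Psi(\e)$ and $\Psi_j=\E_\e\,\e_j\Psi(\e)$ for $1\le j\le M$, where $\e$ is uniformly distributed.

\begin{lemma}\label{l:bessel}
For every $y\in L^p$,
\[\sum_{j=1}^M\norm{\Psi_j}^p\le\Big\Vert\Big(\sum_{j=1}^M|\Psi_j|^2\Big)^{1/2}\Big\Vert^p\le\E_\e\norm{\Psi(\e)-y}^p.\]
\end{lemma}

\begin{proof}
The inequalities of Bessel and Jensen give, pointwise,
\[\sum_j|\Psi_j|^p\le\Big(\sum_j|\Psi_j|^2\Big)^{p/2}\le\big(\E_\e|\Psi(\e)-y|^2\big)^{p/2}\le\E_\e|\Psi(\e)-y|^p.\]
Now integrate.
\end{proof}

The next lemma says that a bounded map cannot be sensitive to too many groups of variables. Let $x=(x_{j,i})$ be an array of independent random variables with $M$ rows and $K$ columns, and let $x'$ be an independent copy. Independently of these, choose $i_1,\dots,i_M\in\{1,\dots,K\}$ and $\e\in\{\pm1\}^M$ uniformly at random. Form $x_\e$ from $x$ by replacing $x_{j,i_j}$ with $x'_{j,i_j}$ for each $j$ such that $\e_j=-1$. Thus at most one entry changes in each row. Finally, let $x^{*j}$ be obtained from $x$ by applying a fixed measure-preserving transformation to row $j$.

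\begin{lemma}\label{l:bounded}
Let $F$ be a function of the array with values in the ball of radius $D$ about zero in $L^p$, and put $\tau=\tn{F(x_\e)-F(x)}$. Then
\[\Big(\frac1M\sum_{j=1}^M\tn{F(x)-F(x^{*j})}^p\Big)^{1/p}\le8\tau+2\Big(p^2(4D)^{p-2}\tau^2\frac KM\Big)^{1/p}.\]
\end{lemma}

\begin{proof}
Denote the $j$-th rows of $x$ and $x'$ by $x_j$ and $x_j'$, and let $x^{(j)}$ be $x$ with $x_j$ replaced by $x_j'$. The pairs $(x,x^{(j)})$ and $(x^{*j},x^{(j)})$ have the same distribution, so
\[\tn{F(x)-F(x^{*j})}\le2\tn{F(x)-F(x^{(j)})}.\]
For a possible value $y$ of row $j$, let $H_j(y)$ be the average over $\e$ of the value of $F$ at $x_\e$ with row $j$ replaced by $y$. The random function $H_j$ is independent of $x_j$, $x_j'$ and $i_j$. The vector $H_j(x_j)-F(x)$ is the average of $F(x_\e)-F(x)$ over the half-cube $\e_j=1$, so $\tn{H_j(x_j)-F(x)}\le2\tau$. The vector $H_j(x_j')-F(x^{(j)})$ has the same distribution. It therefore suffices to prove that
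\begin{equation}\label{eq:goal}
\sum_j\E\norm{H_j(x_j)-H_j(x_j')}^p\le p^2(4D)^{p-2}\tau^2K.
\end{equation}

The Mazur function $\mathsf m(t)=|t|^{p/2}\operatorname{sgn}t$ satisfies
\[2^{2-p}|t-t'|^p\le|\mathsf m(t)-\mathsf m(t')|^2\le(p/2)^2\max\{|t|,|t'|\}^{p-2}|t-t'|^2.\]
Put $\Psi(\e)=F(x_\e)$. Then $H_j(x_j)=\Psi_0+\Psi_j$ and $H_j(x_j^{[i_j]})=\Psi_0-\Psi_j$. Both functions are bounded in modulus by $2b$, where $b=\E_\e|\Psi(\e)|$ has norm at most $D$ in $L^p$. Applying (\ref{eq:ES}) to the $L^2$-valued function $\mathsf m\circ H_j$, we obtain
\begin{align*}
\E\norm{H_j(x_j)-H_j(x_j')}^p&\le2^{p-2}K\,\E\int|\mathsf m(\Psi_0+\Psi_j)-\mathsf m(\Psi_0-\Psi_j)|^2\\
&\le2^{p-2}Kp^2\,\E\int(2b)^{p-2}|\Psi_j|^2.
\end{align*}
By H\"older's inequality and Lemma \ref{l:bessel},
\[\int b^{p-2}\sum_j|\Psi_j|^2\le D^{p-2}\big(\E_\e\norm{F(x_\e)-F(x)}^p\big)^{2/p}.\]
Since $2/p\le1$, the expectation of the right-hand side is at most $D^{p-2}\tau^2$. This proves (\ref{eq:goal}).
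\end{proof}

By {\em weights} we mean positive numbers $\alpha=(\alpha_i)_{i\in I}$ with sum one, indexed by a finite set $I\subset\N$. Their {\em mesh} is $\max_i\alpha_i$. If the mesh is at most $1/K$, then $I$ splits into $K$ sets of weight at most $2/K$: group the indices according to which of $K$ equal subintervals of $(0,1]$ contains the corresponding partial sum.

\begin{lemma}\label{l:conc}
For all $m\in\N$ and $B,\theta,\kappa>0$ there is $\eta>0$ with the following property. Let $\alpha$ be weights of mesh at most $\eta$, and let $\sigma=(\sigma_i)_{i\in I}$ be independent random variables. Let $h$ be a function of $\sigma$ with values in the ball of radius $B$ about zero in $\ell^p_m$. Suppose that $\norm{h(\sigma)-h(\sigma')}\le\kappa$ whenever $\sigma$ and $\sigma'$ differ on a set of weight at most $\theta$. Then $\tn{h(\sigma)-b}\le3\kappa$ for some $b\in\ell^p_m$.
\end{lemma}

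\begin{proof}
Cover the ball by $J=J(m,B,\kappa)$ balls of radius $\kappa$ with centres in it. One of them, with centre $b$, has a preimage $\Sigma$ of probability at least $1/J$. Let $\varphi(\sigma)$ be the least weight of a set on which $\sigma$ differs from a member of $\Sigma$. By (\ref{eq:ES}), the variance of $\varphi$ is at most $\sum\alpha_i^2\le\eta$. As $\varphi$ vanishes on $\Sigma$, we get $(\E\varphi)^2\le J\eta$. Hence $\varphi>\theta$ with probability at most $(J+1)\eta/\theta^2$. Now $\norm{h-b}\le2\kappa$ where $\varphi\le\theta$, and $\norm{h-b}\le2B$ everywhere. The claim follows for small $\eta$.
\end{proof}

\section{Maps on Hamming graphs}

Call two $k$-element sets {\em adjacent} if they have exactly $k-1$ common elements. Kalton and Randrianarivony \cite{KR} proved that a Lipschitz map from the $k$-subsets of $\N$ to $\ell^p$ concentrates on the $k$-subsets of some infinite set. We need a finite version, in which the Lipschitz condition is only assumed on average, with respect to a measure chosen in advance.

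Fix $k\in\N$ and $B\ge1$. Call a map $w$ from the $k$-subsets of $\{1,\dots,G\}$ to $\R_+^G$ {\em admissible} if for every $a$
\[\norm{w(a)}_p\le B\qquad\text{and}\qquad\sum_{g=\min a}^{\max a}w(a)_g^p\ge1.\]

\begin{lemma}\label{l:ham}
There are $G>k$ and a probability measure $\mu$ on the pairs of adjacent $k$-subsets of $\{1,\dots,G\}$ such that every admissible $w$ satisfies
\[\int\norm{w(a)-w(a')}_p^p\,d\mu(a,a')\ge\frac1{2k}.\]
\end{lemma}

\begin{proof}
Fix $G$. Let $\mathcal C$ be the set of vectors $(t_{a,a'})$, indexed by adjacent pairs, for which some admissible $w$ satisfies $\norm{w(a)-w(a')}_p^p\le t_{a,a'}$ for all pairs. This set is non-empty and convex. Indeed, if $w$ and $\bar w$ are admissible, then so is the coordinatewise mean $(\theta w^p+(1-\theta)\bar w^p)^{1/p}$, and Minkowski's inequality gives the required bounds for it. Suppose that $\mathcal C$ misses the open convex set of vectors with all entries less than $1/(2k)$. A functional separating the two sets has non-negative coefficients, and after normalization it is the required $\mu$.

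Consequently, if the lemma fails, then for every $G>k$ there is an admissible map with $\norm{w(a)-w(a')}_p^p<1/(2k)$ for all adjacent pairs. A coordinatewise limit of a subsequence of these maps is a map $w$ from the $k$-subsets of $\N$ to $\ell^p$. It satisfies both conditions of admissibility, and $\norm{w(a)-w(a')}^p\le1/(2k)$ for all adjacent pairs.

Write sets as increasing tuples, and take all limits along a free ultrafilter on $\N$. Put $w_k=w$, and let $w_{i-1}(a_1,\dots,a_{i-1})$ be the weak limit of $w_i(a_1,\dots,a_{i-1},b)$ as $b\to\infty$. Weak lower semicontinuity of the norm gives
\[\norm{w_i(a_1,\dots,a_{i-1},a_i)-w_i(a_1,\dots,a_{i-1},b)}^p\le\frac1{2k}\]
for $b>a_i$, and then
\[\norm{w_i(a_1,\dots,a_i)-w_{i-1}(a_1,\dots,a_{i-1})}^p\le\frac1{2k}.\]
If a bounded family $h_b$ tends weakly to zero in $\ell^p$, then $\lim\norm{y+h_b}^p=\norm y^p+\lim\norm{h_b}^p$ for every $y$. Using this $k$ times, we obtain
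\[\lim_{a_1}\cdots\lim_{a_k}\norm{w(a_1,\dots,a_k)-w_0}^p\le\frac12.\]
The restriction of $w_0$ to $[a_1,\infty)$ tends to zero in norm as $a_1\to\infty$. So for some $a$ the restriction of $w(a)$ to $[\min a,\infty)$ has norm less than one, a contradiction.
\end{proof}

\section{Averaging an embedding}

Fix $r\ge1$ and $s\in\N$. Let $S$ be the unit sphere of $\ell^r$, with basis vectors $e_i$, and give $S^s$ the maximum metric. For $\zeta=(\zeta_1,\dots,\zeta_s)\in S^s$ put $\zeta^*=(-\zeta_1,\zeta_2,\dots,\zeta_s)$.

Given weights $\alpha$ and an array of signs $\sigma=(\sigma_{l,i})$, where $l\le s$ and $i\in I$, define $\zeta^\alpha(\sigma)\in S^s$ by
\[\zeta^\alpha(\sigma)_l=\sum_{i\in I}\sigma_{l,i}\,\alpha_i^{1/r}e_i.\]
Changing the signs of a row on a set of weight at most $\theta$ moves the corresponding vector by at most $2\theta^{1/r}$. Passing from $\zeta$ to $\zeta^*$ amounts to negating the first row. When $\sigma$ is uniformly distributed, we call $\zeta^\alpha(\sigma)$ a {\em random point of mesh} $\max_i\alpha_i$.

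\begin{definition}\label{d:inv}
Let $E$ and $Z$ be Banach spaces. A {\em test map of size $R$} is a Lipschitz map $T\colon S^s\to E$ such that $\norm{T\zeta-T\zeta^*}=R$ for all $\zeta$. It is {\em $C$-invisible from $Z$} if for every $m$ there is $\eta(m)>0$ such that
\[\tn{F(T\zeta)-F(T\zeta^*)}\le C\]
for every map $F\colon E\to\ell^p_m(Z)$ with $\omega_F(1)\le1$ and every random point $\zeta$ of mesh at most $\eta(m)$.
\end{definition}

The following theorem passes from finitely many copies of $Z$ to infinitely many.

\begin{theorem}\label{th:main}
Let $r<q$, and let $Z$ be a closed subspace of $L^p$. Suppose that there is a test map $T\colon S^s\to E$ of size $R$ that is $C$-invisible from $Z$. Then every map $f\colon\ell^q(E)\to\ell^p(Z)$ with $\omega_f(1)\le1$ satisfies $\rho_f(R)\le C+13$.
\end{theorem}

\begin{proof}
Suppose that $\rho_f(R)>C+13$. Let $A$ bound both the Lipschitz constant of $T$ and the norms of its values. We regard $\ell^p(Z)$ as a subspace of $L^p$ when applying Lemmas \ref{l:bessel} and \ref{l:bounded}.

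\smallskip
{\em Step 1: the parameters.} Since $q>r$, we can choose integers $k$ and $N$ with
\begin{equation}\label{eq:N}
A(2/k)^{1/r}N^{1/q}\le1\qquad\text{and}\qquad N>2\cdot4^pk.
\end{equation}
Take $G$ and $\mu$ from Lemma \ref{l:ham} with $B=1+R$. We call the $k$-subsets of $\{1,\dots,G\}$ {\em profiles}.

Next choose integers $M_h$ and $K_h$ for $h=G,G-1,\dots,k$, in this order. Put
\[n_h=N+\sum_{a\colon\max a>h}M_{\max a},\qquad D_h=2+An_h^{1/q},\]
where the sum is over profiles. These numbers depend only on earlier choices. Using $q>r$ again, we can arrange that
\begin{equation}\label{eq:M}
2A(2/K_h)^{1/r}M_h^{1/q}\le1\qquad\text{and}\qquad p^2(4D_h)^{p-2}K_h/M_h\le1.
\end{equation}
Let $n=N+\sum_aM_{\max a}$, and identify $E^n$ with the first $n$ summands of $\ell^q(E)$.

We now choose, in increasing order of $g=1,\dots,G$, disjoint finite sets $I_g\subset\N$ and integers $0=m_0<m_1<\dots<m_G$. A profile $a$ determines weights $\alpha^a$ on $\bigcup_{g\in a}I_g$, equal to $1/(k|I_g|)$ on $I_g$. For an array $\sigma$ of signs defined on these sets, write
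\[u(a,\sigma)=T\big(\zeta^{\alpha^a}(\sigma)\big),\qquad u^*(a,\sigma)=T\big(\zeta^{\alpha^a}(\sigma)^*\big).\]
At stage $g$, first take $I_g$ so large that $1/|I_g|$ is at most each of the numbers $\eta(m_1),\dots,\eta(m_{g-1})$ and each $1/K_h$. Let $\mathcal K_g\subset E^n$ be the set of vectors all of whose entries are zero or have the form $u(a,\sigma)$ with $\max a\le g$. This set is finite and is already determined. So we can take $m_g$ such that
\begin{equation}\label{eq:tail}
\norm{Q_gf(x)}\le1\quad\text{for all }x\in\mathcal K_g,
\end{equation}
where $Q_g$ is the projection of $\ell^p(Z)$ onto the coordinates beyond $m_g$. Put $P_g=Q_{g-1}-Q_g$, with $Q_0$ the identity.

If $a$ and $a'$ are adjacent, then
\begin{equation}\label{eq:adj}
\norm{u(a,\sigma)-u(a',\sigma)}\le A(2/k)^{1/r}\le N^{-1/q}.
\end{equation}

\smallskip
{\em Step 2: the average.} Assign profiles $a_j$ to the indices $j=N+1,\dots,n$ so that each profile $a$ occurs $M_{\max a}$ times. Choose the following objects independently:
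\begin{itemize}
\item uniformly distributed arrays of signs $\sigma_1,\dots,\sigma_n$, defined on $I_1\cup\dots\cup I_G$;
\item pairs of profiles $(a_j^+,a_j^-)$, $1\le j\le N$, each with distribution $\mu$;
\item a uniformly distributed permutation $\pi$ of $\{1,\dots,n\}$.
\end{itemize}
Abbreviate $u_j(a)=u(a,\sigma_j)$ and $u_j^*(a)=u^*(a,\sigma_j)$. Put
\[\Phi(v_1,\dots,v_n)=f(v_{\pi(1)},\dots,v_{\pi(n)}),\qquad z=\big(u_j(a_j)\big)_{j>N}.\]
Define two random maps from $E$ to $\ell^p(Z)$:
\begin{align*}
F_0(v)&=\Phi\big(v,u_2(a_2^+),\dots,u_N(a_N^+),z\big),\\
F(v)&=\E_\e\,\Phi\big(v,u_2(a_2^{\e_2}),\dots,u_N(a_N^{\e_N}),z\big).
\end{align*}
They are independent of $\sigma_1$ and of $(a_1^+,a_1^-)$. Both have $\omega(1)\le1$, and by (\ref{eq:adj}) we have $\norm{F(v)-F_0(v)}\le1$ for all $v$. For each profile $a$ define $w(a)\in\R_+^G$ by
\[w(a)_g=\tn{P_g\big(F(u_1(a))-F(u_1^*(a))\big)}.\]
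Clearly $\norm{w(a)}_p\le1+R$. We will show that $w$ is admissible and violates Lemma \ref{l:ham}.

\smallskip
{\em Step 3: $w$ varies slowly.} Negating the first row of $\sigma_1$ preserves its distribution. Hence, by the triangle inequality,
\[\norm{w(a)-w(a')}_p\le2\tn{F(u_1(a))-F(u_1(a'))}\]
for all profiles $a,a'$. Put
\[\Psi(\e)=\Phi\big(u_1(a_1^{\e_1}),\dots,u_N(a_N^{\e_N}),z\big),\qquad\e\in\{\pm1\}^N.\]
Then $F(u_1(a_1^+))-F(u_1(a_1^-))=2\Psi_1$. By (\ref{eq:adj}), the range of $\Psi$ has diameter at most one, so Lemma \ref{l:bessel} gives $\sum_{j=1}^N\norm{\Psi_j}^p\le1$. Because of the random permutation, $\Psi_1,\dots,\Psi_N$ have the same distribution. Therefore
\begin{equation}\label{eq:slow}
\int\norm{w(a)-w(a')}_p^p\,d\mu(a,a')\le4^p\,\E\norm{\Psi_1}^p\le\frac{4^p}N<\frac1{2k}.
\end{equation}

\smallskip
{\em Step 4: $w$ is admissible.} Fix a profile $a$, and let $g=\min a$ and $h=\max a$. The random vector
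\[\Delta=F_0(u_1(a))-F_0(u_1^*(a))\]
always has norm greater than $C+13$. We estimate its initial and final parts.

The map $F_0-Q_{g-1}F_0$ takes values in $\ell^p_{m_{g-1}}(Z)$ and is independent of $\sigma_1$. It is zero if $g=1$. Otherwise the mesh of $\alpha^a$ is at most $\eta(m_{g-1})$, and invisibility applies. In either case
\begin{equation}\label{eq:head}
\tn{\Delta-Q_{g-1}\Delta}\le C.
\end{equation}

For the final part, consider the vector
\[x=\big(u_1(a),u_2(a_2^+),\dots,u_N(a_N^+),z\big)\in E^n.\]
Let $J$ be the set of the $M_h$ indices $j>N$ with $a_j=a$. For $j\in J$ let $\Delta^j$ be $\Phi(x)$ minus the value of $\Phi$ at the vector obtained from $x$ by replacing $u_j(a)$ with $u_j^*(a)$. Exchanging the indices $1$ and $j$ shows that $\Delta^j$ has the same distribution as $\Delta$.

Condition on all random choices other than $\sigma_j$, $j\in J$, and regard $Q_h\Phi(x)$ as a function of these $M_h$ arrays. Replacing at most $n_h$ entries of $x$ by zero gives an element of $\mathcal K_h$, and $\mathcal K_h$ is invariant under permutations. So (\ref{eq:tail}) yields
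\[\norm{Q_h\Phi(x)}\le1+\big(1+An_h^{1/q}\big)=D_h.\]
Split the support of $\alpha^a$ into $K_h$ sets of weight at most $2/K_h$. This cuts the relevant part of each $\sigma_j$ into $K_h$ independent pieces, which we take as the entries of one row in Lemma \ref{l:bounded}. Changing one piece in each of the $M_h$ rows moves $x$ by at most $2A(2/K_h)^{1/r}M_h^{1/q}\le1$. Thus $\tau\le1$ in that lemma. By (\ref{eq:M}), the conditional expectation of $M_h^{-1}\sum_{j\in J}\norm{Q_h\Delta^j}^p$ is at most $10^p$. Removing the conditioning, we get
\begin{equation}\label{eq:end}
\tn{Q_h\Delta}\le10.
\end{equation}

By (\ref{eq:head}) and (\ref{eq:end}), $\tn{(P_g+\dots+P_h)\Delta}\ge3$. Replacing $F_0$ by $F$ changes $\Delta$ by at most $2$ in norm. Hence $w(a)_g^p+\dots+w(a)_h^p\ge1$. So $w$ is admissible, and (\ref{eq:slow}) contradicts Lemma \ref{l:ham}.
\end{proof}

\section{Non-existence of embeddings into $\ell^p$}

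\begin{theorem}\label{th:A}
Let $1\le r<q<\infty$ and $1\le p<\infty$. Then $\ell^q(\ell^r)$ admits neither a uniform nor a coarse embedding into $\ell^p$. If $p\ge2$, every map $f\colon\ell^q(\ell^r)\to\ell^p$ satisfies
\[\rho_f(R)\le19\,\omega_f(t)\qquad\text{for all }R,t>0.\]
\end{theorem}

\begin{proof}
By (\ref{eq:gap}) and Theorem \ref{th:known}(a), only the inequality needs proof. It is trivial if $\omega_f(t)$ is zero or infinite, so after rescaling we may assume that $t=1$ and $\omega_f(1)=1$.

Take $E=\ell^r$, $Z=\R$, $s=1$ and $T\zeta=R\zeta/2$. This is a test map of size $R$. Let $F\colon E\to\ell^p_m$ satisfy $\omega_F(1)\le1$, and put $h(\sigma)=F(T\zeta^\alpha(\sigma))-F(0)$. The hypotheses of Lemma \ref{l:conc} hold with $B=1+R$, $\theta=R^{-r}$ and $\kappa=1$. If the mesh of $\alpha$ is small enough in terms of $m$ and $R$, we get $\tn{h(\sigma)-h(-\sigma)}\le6$. Thus $T$ is $6$-invisible from $\R$, and Theorem \ref{th:main} applies.
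\end{proof}

Since $L^q$ contains $\ell^q(\ell^2)$, we obtain the following from Theorem \ref{th:known}(a),(b).

\begin{corollary}\label{c:Lq}
Let $1\le p,q<\infty$. The space $L^q$ embeds uniformly, or coarsely, into $\ell^p$ if and only if $q\le2$. \qed
\end{corollary}

In particular, for $p>2$ coarse embeddability of a separable metric space into $\ell^p$ is not determined by its finite subsets, in contrast with the Hilbert space case.

\section{Non-existence of embeddings into $\ell^p(\ell^2)$}

To treat this larger target we need a test map that is invisible from Hilbert space. It will be a sum of exponentials of Gaussian variables.

We use Rosenthal's inequality \cite{Ros}: if $q>2$ and $d_1,\dots,d_s$ are independent random variables of mean zero, then
\[\Big\Vert\sum_ld_l\Big\Vert_q\le C_q\Big(\Big(\sum_l\norm{d_l}_q^q\Big)^{1/q}+\Big(\sum_l\norm{d_l}_2^2\Big)^{1/2}\Big).\]
In this section $r=2$, so that $S$ is the unit sphere of $\ell^2$.

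\begin{lemma}\label{l:exp}
Let $q>2$ and $R>0$. There are $s\in\N$, $\delta>0$ and a test map $T\colon S^s\to L^q$ of size $R$, symmetric in its $s$ arguments, with the following property. Suppose that $\norm{\zeta_l-\zeta_l'}\le(8/s)^{1/2}$ for every $l$, and that for $l\ne l'$ all inner products of $\zeta_l,\zeta_l'$ with $\zeta_{l'},\zeta_{l'}'$ have modulus at most $\delta$. Then $\norm{T\zeta-T\zeta'}\le1$.
\end{lemma}

\begin{proof}
Realize a sequence of independent standard Gaussian variables on $[0,1]$. For $\xi\in\ell^2$ let $\gamma(\xi)$ be their linear combination with coefficients $\xi$. If $\xi\in S$, then $\norm{e^{\lambda\gamma(\xi)}}_t=e^{t\lambda^2/2}$. For $\lambda>0$ put
\[T\zeta=c\sum_{l=1}^se^{\lambda\gamma(\zeta_l)},\qquad c=R\big/\norm{e^{\lambda\gamma(\xi)}-e^{-\lambda\gamma(\xi)}}_q,\]
where $\xi$ is any point of $S$. Then $\norm{T\zeta-T\zeta^*}_q=R$. Restricting to the set where $\gamma(\xi)>0$ shows that the denominator of $c$ is at least $2^{-1/q}e^{q\lambda^2/2}-1$. So $c\le2Re^{-q\lambda^2/2}$ for large $\lambda$.

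Along a great circle $\xi(\theta)$ of unit speed, the derivative of $e^{\lambda\gamma(\xi)}$ is $\lambda\gamma(\dot\xi)e^{\lambda\gamma(\xi)}$. Its two random factors are independent, because $\dot\xi\perp\xi$. It follows that for $t\in\{2,q\}$ and $\xi,\xi'\in S$,
\begin{equation}\label{eq:lip}
\norm{e^{\lambda\gamma(\xi)}-e^{\lambda\gamma(\xi')}}_t\le C_q'\lambda e^{t\lambda^2/2}\norm{\xi-\xi'}.
\end{equation}
In particular, $T$ is Lipschitz.

Suppose first that $\zeta$ and $\zeta'$ satisfy the hypothesis with $\delta=0$. Then the functions $d_l=e^{\lambda\gamma(\zeta_l)}-e^{\lambda\gamma(\zeta_l')}$ are independent and have mean zero. Rosenthal's inequality and (\ref{eq:lip}) give
\[\norm{T\zeta-T\zeta'}_q\le C_q''R\lambda\big(s^{1/q-1/2}+e^{-(q-2)\lambda^2/2}\big).\]
Choose $\lambda$, and then $s$, so that this is at most $1/2$.

The number $\norm{T\zeta-T\zeta'}_q$ depends only on the Gram matrix of the $2s$ vectors involved. We may therefore assume that these lie in a fixed subspace of dimension $2s$. By compactness and the continuity of $T$, the bound $1$ holds for some $\delta>0$.
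\end{proof}

\begin{theorem}\label{th:B}
Let $2<q<\infty$ and $1\le p<\infty$. Then $L^q$ admits neither a uniform nor a coarse embedding into $\ell^p(\ell^2)$. If $p\ge2$, every map $f\colon L^q\to\ell^p(\ell^2)$ satisfies
\[\rho_f(R)\le49\,\omega_f(t)\qquad\text{for all }R,t>0.\]
\end{theorem}

\begin{proof}
We make the same reductions as in Theorem \ref{th:A}. Since $\ell^q(L^q)$ is isometric to $L^q$, it suffices by Theorem \ref{th:main} to show that the map $T$ of Lemma \ref{l:exp} is $36$-invisible from $\ell^2$. Let $A$ bound the Lipschitz constant of $T$ and the norms of its values.

Let $F=(F_1,\dots,F_m)\colon L^q\to\ell^p_m(\ell^2)$ satisfy $\omega_F(1)\le1$. Let $\zeta=\zeta^\alpha(\sigma)$ be a random point of mesh at most $\eta$, where $\eta\le1/s$ will be small in terms of $m$, $p$ and $T$ only. We must bound $\tn\beta$, where $\beta\in\ell^p_m$ is the random vector with coordinates
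\[\beta_j=\norm{F_j(T\zeta)-F_j(T\zeta^*)}.\]

We have $\norm\beta\le1+R$. Changing a set of columns of $\sigma$ of weight at most $(2A)^{-2}$ moves each of $T\zeta$ and $T\zeta^*$ by at most $1$, and so moves $\beta$ by at most $2$. Apply Lemma \ref{l:conc} to the columns, with $\kappa=2$. For small $\eta$ it gives $\tn{\beta-b}\le6$ for some $b$. Hence
\begin{equation}\label{eq:beta}
\tn\beta\le\norm{\E\beta}+12.
\end{equation}

To estimate $\E\beta$, split the support of $\alpha$ into $s$ sets of weight at most $2/s$. This turns $\sigma$ into an $s\times s$ array of independent pieces. Form $\sigma_\e$ as in Lemma \ref{l:bounded}, and put $\zeta'=\zeta^\alpha(\sigma_\e)$. Then $\norm{\zeta_l-\zeta_l'}\le(8/s)^{1/2}$ for all $l$. The pairs $(\zeta_l,\zeta_l')$ are independent, and each inner product between vectors from different pairs has second moment $\sum\alpha_i^2\le\eta$. By Lemma \ref{l:exp} and Chebyshev's inequality, $\norm{T\zeta-T\zeta'}\le1$ outside an event of probability at most $4s^2\eta/\delta^2$. On that event we still have $\norm{F(T\zeta)-F(T\zeta')}\le1+2A$. So for small $\eta$,
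\[\tn{F(T\zeta)-F(T\zeta')}\le2.\]

Now apply Lemma \ref{l:bounded} with exponent $2$ and $M=K=s$ to the Hilbert-valued function $\sigma\mapsto F_j(T\zeta^\alpha(\sigma))$, transforming a row by negating it. Since $T$ is symmetric, all rows contribute equally. Therefore
\[\E\beta_j\le(\E\beta_j^2)^{1/2}\le12\big(\E\norm{F_j(T\zeta)-F_j(T\zeta')}^2\big)^{1/2}.\]
Raise this to the power $p$, use Jensen's inequality, and sum over $j$. We get $\norm{\E\beta}\le24$, and (\ref{eq:beta}) gives $\tn\beta\le36$.
\end{proof}

Together with Theorems \ref{th:known} and \ref{th:A}, this gives the full picture for the three families.

\begin{corollary}
Let $1\le p,q<\infty$. Let $X$ be the $i$-th of the spaces $\ell^q$, $\ell^q(\ell^2)$, $L^q$, and let $Y$ be the $j$-th of the spaces $\ell^p$, $\ell^p(\ell^2)$, $L^p$. The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ embeds uniformly into $Y$;
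\item[(b)] $X$ embeds coarsely into $Y$;
\item[(c)] either $q\le2$, or $q\le p$ and $i\le j$. \qed
\end{enumerate}
\end{corollary}

\section{Linear consequences}\label{s:lin}

We recall two results on subspaces of $L^q$, $2<q<\infty$.

\begin{theorem}[Johnson and Odell \cite{JO}]\label{th:JO}
A closed subspace of $L^q$ either contains an isomorphic copy of $\ell^2$ or is isomorphic to a subspace of $\ell^q$. \qed
\end{theorem}

\begin{theorem}[Haydon, Odell and Schlumprecht \cite{HOS}]\label{th:HOS}
A closed subspace of $L^q$ either contains an isomorphic copy of $\ell^q(\ell^2)$ or is isomorphic to a subspace of $\ell^q\oplus\ell^2$. \qed
\end{theorem}

The second dichotomy is exactly the dividing line for non-linear embeddings into $\ell^p$.

\begin{theorem}
Let $2<q\le p<\infty$. For a closed subspace $X$ of $L^q$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ embeds uniformly into $\ell^p$;
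\item[(b)] $X$ embeds coarsely into $\ell^p$;
\item[(c)] $X$ is linearly isomorphic to a subspace of $\ell^q\oplus\ell^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{th:known}, the space $\ell^q\oplus\ell^2$ embeds in both senses into $\ell^p\oplus\ell^p$, which is isomorphic to $\ell^p$. If (c) fails, then $X$ contains $\ell^q(\ell^2)$ by Theorem \ref{th:HOS}, and Theorem \ref{th:A} excludes (a) and (b).
\end{proof}

To treat arbitrary Banach spaces, we differentiate the average used in Step 3 above. We need the following criterion.

\begin{theorem}[Lindenstrauss and Pe\l czy\'nski \cite{LP}]\label{th:LP}
A separable Banach space $X$ is isomorphic to a subspace of $L^p$ provided there is a constant $L$ with the following property. Whenever finite families $(x_i)$ and $(y_j)$ in $X$ satisfy
\begin{equation}\label{eq:dom}
\sum_j|\phi(y_j)|^p\le\sum_i|\phi(x_i)|^p\quad\text{for all }\phi\in X^*,
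\end{equation}
one has $\sum_j\norm{y_j}^p\le L^p\sum_i\norm{x_i}^p$. \qed
\end{theorem}

The next statement is an analogue of Kalton's theorem \cite{Kal85} that $X$ embeds linearly into $L^1$ if $\ell^1(X)$ embeds linearly into $L^0$; see also \cite{AKR}.

\begin{proposition}\label{p:lin}
Let $2\le p<\infty$, and let $X$ be a Banach space. If $\ell^p(X)$ embeds uniformly or coarsely into $L^p$, then $X$ is isomorphic to a subspace of $L^p$.
\end{proposition}

\begin{proof}
A non-separable Banach space contains uncountable sets with arbitrarily large separation, so $X$ is separable. By (\ref{eq:gap}) there are $f_0$ and $R$ with $\omega_{f_0}(1)\le1/3$ and $\rho_{f_0}(R)\ge6$. Fix a dense sequence in $\ell^p(X)$, and let $f(x)$ be the value of $f_0$ at the first term within distance $1$ of $x$. Then $f$ is Borel, $\omega_f(1)\le1$ and $\rho_f(R)\ge5$.

Let $(x_i)$ and $(y_j)$ be non-zero vectors satisfying (\ref{eq:dom}), and let $X_0$ be their span. Let $\nu$ be the distribution that selects $x_i/\norm{x_i}$ with probability proportional to $\norm{x_i}^p$. Fix $N\in\N$ and $\Lambda>0$, and put $t=N^{-1/p}/2$. Independently choose $u_1,\dots,u_N$ uniformly in the ball of radius $\Lambda$ in $X_0$, vectors $v_1,\dots,v_N$ with distribution $\nu$, and a uniformly distributed permutation of $\{1,\dots,N\}$. Let $\Phi$ be $f$ with its first $N$ arguments so permuted and the others equal to zero. For $u\in X_0$ put
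\[F(u)=\E_\e\,\Phi(u,u_2+\e_2tv_2,\dots,u_N+\e_Ntv_N).\]
Then $\omega_F(1)\le1$. Also $\norm{F(u)-\Phi(u,u_2,\dots,u_N)}\le1$, so $\rho_F(R)\ge3$. As in Step 3 of the proof of Theorem \ref{th:main}, Lemma \ref{l:bessel} and symmetry give
\begin{equation}\label{eq:diff}
\tn{F(u_1+tv_1)-F(u_1-tv_1)}\le2N^{-1/p}=4t.
\end{equation}

Let $\tilde F$ be the convolution of $F$ with a fixed smooth probability density supported in the unit ball of $X_0$. Then $\norm{\tilde F-F}\le1$, so $\rho_{\tilde F}(R)\ge1$. Since $\omega_F(1)\le1$, the first and second derivatives of $\tilde F$ are bounded independently of $N$, $\Lambda$ and the random choices. The formula $Uv=\partial_v\tilde F(u_1)$ defines a linear map $U$ from $X_0$ to the space of $L^p$-valued random vectors with norm $\tn\cdot$, which is itself an $L^p$-space.

The vector $u_1$ is independent of $F$ and $v_1$. Translating it by a vector of norm at most $R+1$ changes its distribution by $o(1)$ in total variation as $\Lambda\to\infty$. So by convexity (\ref{eq:diff}) holds for $\tilde F$ with $4t+o(1)$ on the right. Taylor's formula then gives
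\[\Big(\int\tn{Uv}^p\,d\nu(v)\Big)^{1/p}\le2+O(t)+o(1)/t.\]
On the other hand, if $y\in X_0$ has norm $R$, then
\[1\le\int_0^1\tn{\partial_y\tilde F(u_1+\theta y)}\,d\theta\le\tn{Uy}+o(1).\]
Choosing $N$ and then $\Lambda$ large, we obtain
\[\sum_i\tn{Ux_i}^p\le3^p\sum_i\norm{x_i}^p\qquad\text{and}\qquad\tn{Uy_j}\ge\frac{\norm{y_j}}{2R}\quad\text{for all }j.\]
Applying (\ref{eq:dom}) pointwise and integrating gives $\sum_j\tn{Uy_j}^p\le\sum_i\tn{Ux_i}^p$. Thus Theorem \ref{th:LP} applies with $L=6R$.
\end{proof}

\begin{theorem}
Let $2<p<\infty$. For an arbitrary Banach space $X$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\ell^p(X)$ embeds uniformly into $\ell^p$;
\item[(b)] $\ell^p(X)$ embeds coarsely into $\ell^p$;
\item[(c)] $X$ is linearly isomorphic to a subspace of $\ell^p$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (c) holds, then $\ell^p(X)$ embeds linearly into $\ell^p(\ell^p)=\ell^p$. Conversely, assume (a) or (b). By Proposition \ref{p:lin}, $X$ is isomorphic to a subspace of $L^p$. It cannot contain an isomorphic copy of $\ell^2$, for then $\ell^p(\ell^2)$ would embed into $\ell^p$, contrary to Theorem \ref{th:A}. Theorem \ref{th:JO} now gives (c).
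\end{proof}

\section{Open questions}

\noindent(1) Let $p>2$, and suppose that $L^p$ embeds coarsely into a closed subspace $Y$ of $L^p$. Must $Y$ contain an isomorphic copy of $L^p$? Theorem \ref{th:B} shows that $Y$ is not isomorphic to a subspace of $\ell^p(\ell^2)$.

\medskip
\noindent(2) Is there a linear description of all Banach spaces that embed coarsely into a given $\ell^p$, $p>2$? Section \ref{s:lin} provides one for subspaces of $L^q$, $2<q\le p$, and for $\ell^p$-sums of copies of a single space.

\medskip
\noindent(3) Suppose that $q<r$ and $r>2$. For which $p$, if any, does $\ell^q(\ell^r)$ embed uniformly or coarsely into $\ell^p$?

\end{document}
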